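\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{ques}[teo]{Question}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ki}{\mathcal{K}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\rH}{\underline{H}^1}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\HT}{H_{\mathrm{T}}}
\newcommand{\En}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\centerline{\Large Boundary values and the unitary cohomology of solvable groups\footnote{MSC: Primary 20J06; Secondary 20F16, 20F65, 22D10, 60J50}}

\vspace*{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
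\end{center}

\centerline{\textsc{Abstract}}

\begin{center}
\parbox{11cm}{\small
Gournay proved that Liouville groups have no reduced $\ell^p$-cohomology in degree one. We develop a method of boundary values for arbitrary unitary representations. The main theorem says that the spectral measure of a harmonic cocycle, with respect to an abelian normal subgroup, is carried by eigenvalues of the Poisson boundary.

Two vanishing theorems follow for finitely generated solvable groups. Their first reduced cohomology is zero in every mixing unitary representation. If the group is Liouville and has finite Hirsch length, it is zero in every weakly mixing one, that is, the group has Shalom's property $\HFD$. In particular $\zz_2\wr\zz^2$ has this property, which settles the remaining case of Shalom's problem on lamplighter groups. The method also applies to some non-Liouville groups: Baumslag's finitely presented group containing $\zz_2\wr\zz^k$ has $\HFD$ if and only if $k\le 4$.}
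\end{center}

\section{Introduction}\label{s-intro}

Let $G$ be a finitely generated group and $\pi$ a unitary representation of $G$ on a Hilbert space $\Hi$. This paper studies the first reduced cohomology
\[
\rH(G,\pi)=Z^1(G,\pi)\big/\,\overline{B^1(G,\pi)} .
\]
The representation is \emph{mixing} if its coefficients tend to $0$ at infinity. It is \emph{mildly mixing} if $\pi(g_n)\xi\to\xi$ never holds with $\xi\ne0$ and $g_n$ pairwise distinct. It is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. For infinite groups each condition implies the next.

Cheeger \& Gromov \cite{CG} showed that $\rH(G,\ell^2G)=0$ when $G$ is amenable. Gromov \cite[\S8.$A_1$]{Gro} asked about $\ell^pG$, and Gournay \cite{Gou} obtained vanishing for all Liouville groups and all $1<p<\infty$. One can also keep $p=2$ and ask how far from the regular representation the vanishing extends.

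\begin{ques}\label{q-main}
Let $G$ be an infinite finitely generated solvable group.
\begin{enumerate}
\item[(a)] Is $\rH(G,\pi)=0$ for every mixing $\pi$?
\item[(b)] When is $\rH(G,\pi)=0$ for every weakly mixing $\pi$?
\end{enumerate}
\end{ques}

Tessera \cite{Tes} answered (a) for groups with controlled F{\o}lner sequences. A non-zero class in a mixing representation produces a non-constant harmonic function with gradient in $c_0$. In \cite{Gou}, Gournay asked whether amenable groups can carry such functions, and singled out the solvable case. Amir, Gerasimova \& Kozma \cite{AGK} recently found one on $\zz_2\wr\zz^5$, so (a) cannot be settled by excluding them.

The vanishing in (b) is Shalom's property $\HFD$ \cite{Sha}. It is a quasi-isometry invariant of amenable groups, and an infinite amenable group which has it virtually surjects onto $\zz$. The group $\zz_2\wr\zz$ has $\HFD$ \cite{Sha}, and $\zz_2\wr\zz^d$ does not when $d\ge3$ \cite{BZ}. The case $d=2$ was left open in these works, and to our knowledge it has remained so.

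Our approach is to compare harmonic cocycles with \emph{bounded} harmonic functions. Over the dual of an abelian normal subgroup, a cocycle has a measurable primitive. This primitive is unbounded, and there is no invariant way to measure its size. After one passes to a measure-preserving extension it can be truncated. The random walk then gives the truncation a boundary value, which is an eigenfunction of the normal subgroup on the Poisson boundary.

Call a probability measure $\mu$ on $G$ \emph{admissible} if it is symmetric, has finite second moment and has generating support. Say that $G$ is \emph{Liouville} if, for some admissible $\mu$, all bounded $\mu$-harmonic functions are constant. An \emph{FC-group} is a group whose conjugacy classes are finite. Abelian groups and direct sums of finite groups are examples.

\begin{teo}\label{t-main}
Let $G$ be a finitely generated group and $N\lhd G$ an FC-group. Let $\pi$ be a unitary representation of $G$ without non-zero $N$-invariant vectors, and suppose that $\rH(G,\pi)\neq0$. Then
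\begin{itemize}
\item for every admissible $\mu$, the group $N$ acts non-trivially on the bounded $\mu$-harmonic functions;
\item there are a unit vector $\xi$ and a sequence $(g_n)$ in $G$ such that $\pi(g_nag_n^{-1})\xi\to\xi$ for every $a\in N$.
\end{itemize}
\end{teo}

Both assertions come from the spectral statement mentioned in the abstract, which is Theorem \ref{t-spec}. Amenability is not assumed, and $N$ need not be finitely generated. For Question \ref{q-main} one gets the following.

\begin{teo}\label{t-solv}
Let $G$ be an infinite, finitely generated, virtually solvable group.
\begin{enumerate}
\item[(a)] $\rH(G,\pi)=0$ for every mildly mixing $\pi$, and hence for every mixing $\pi$.
\item[(b)] If $G$ is Liouville and has finite Hirsch length, then $G$ has $\HFD$.
\end{enumerate}
\end{teo}

In (a), ``mildly'' cannot be replaced by ``weakly''. In (b), neither hypothesis can be dropped. The groups $\zz\wr\zz$ and $\zz_2\wr\zz^3$ show this. Without any assumption on the Hirsch length, Theorem \ref{t-series} says that the reduced cohomology of a Liouville solvable group is accounted for by equivariant homomorphisms on the factors of its derived series.

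Following Shalom, say that $G$ has $\HT$ if $\rH(G,\pi)\neq0$ forces $\pi$ to have a non-zero invariant vector.

\begin{cor}\label{c-lamp}
Let $F$ be a non-trivial finite group and $H$ an infinite finitely generated group. Then $F\wr H$ has $\HFD$ if and only if $H$ is virtually $\zz$ or virtually $\zz^2$. The group $F\wr\zz^2$ has $\HT$.
\end{cor}

Since $\HFD$ is a geometric property, there are consequences for quasi-isometries.

\begin{cor}\label{c-qi}
Let $G$ be an infinite finitely generated solvable group of finite Hirsch length. If $G$ is Liouville, then every group quasi-isometric to $G$ virtually surjects onto $\zz$. If $G$ does not have $\HFD$, then every solvable group quasi-isometric to $G$ has non-trivial Poisson boundary for every admissible measure.
\end{cor}

The spectral theorem only involves eigenvalues of the Poisson boundary, and a non-trivial boundary may have no eigenvalue other than the trivial one. Consider Baumslag's finitely presented metabelian groups \cite{Bau}
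\[
\Gamma_k=A_k\rtimes\zz^{2k},\qquad
A_k=\ff_2[x_1^{\pm1},y_1^{\pm1},\dots,x_k^{\pm1},y_k^{\pm1}]\big/(1+x_i+y_i)_{1\le i\le k},
\]
where $\zz^{2k}$ acts by multiplication by monomials. The group $\Gamma_k$ contains $\zz_2\wr\zz^k$, and it is not Liouville for $k\ge3$ \cite{Ers}. Its cohomology changes at a different value of $k$.

\begin{teo}\label{t-baum}
The group $\Gamma_k$ has $\HT$ if $k\le4$. It does not have $\HFD$ if $k\ge5$.
\end{teo}

The threshold comes from comparing $2k-2$ with $k\log_23$, the dimension of a product of $k$ Sierpi\'nski gaskets.

The proofs use the Hilbert structure in an essential way, and they do not address Gromov's question for $p\ne2$. The natural next step is the following.

\begin{ques}
Does a finitely generated solvable group have vanishing first reduced cohomology in every mixing isometric representation on an $L^p$-space, $1<p<\infty$?
\end{ques}

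\section{Definitions and further discussions}

\subsection{Preliminaries}\label{ss-prelim}

A cocycle is a map $b:G\to\Hi$ with $b(gh)=b(g)+\pi(g)b(h)$. The coboundaries are the maps $\partial\xi:g\mapsto\pi(g)\xi-\xi$. The space $Z^1(G,\pi)$ of cocycles carries the topology of pointwise convergence, and $B^1(G,\pi)$ is the subspace of coboundaries.

Fix an admissible measure $\mu$. The \emph{energy}
\[
\En(b)=\sum_{s\in G}\mu(s)\|b(s)\|^2
\]
is finite, because cocycles grow at most linearly. It is the square of a Hilbert norm which defines the topology of $Z^1(G,\pi)$. By symmetry of $\mu$, the scalar product of $b$ with $\partial\xi$ is $-2\langle\sum_s\mu(s)b(s),\xi\rangle$. Hence $\rH(G,\pi)$ is identified with the space of \emph{harmonic} cocycles, those with $\sum_s\mu(s)b(s)=0$; see \cite{EO,Oza}. The closed span of $b(G)$ is a separable invariant subspace. The projection of a harmonic cocycle to an invariant subspace is again harmonic.

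A bounded function $h$ on $G$ is harmonic if $h(g)=\sum_s\mu(s)h(gs)$ for all $g$. The group acts on such functions by left translations. We write $(X_n)$ for the random walk started at the identity, with increments of law $\mu$ multiplied on the right.

Let $N\lhd G$ be an FC-group. For a conjugacy class $C$ of $N$, put
\[
k_C=\frac1{|C|}\sum_{a\in C}a\ \in\cc N .
\]
These elements span the centre of $\cc N$. Let $\Omega$ be the set of unital $*$-homomorphisms $\omega$ from this centre to $\cc$ such that $|\omega(k_C)|\le1$ for all $C$. It is a compact metrisable space on which $G$ acts by conjugation, and $N$ acts trivially on it. When $N$ is abelian, $\Omega$ is the Pontryagin dual of $N$. The \emph{trivial character} $\eps$ is given by $\eps(k_C)=1$ for all $C$.

The commuting normal operators $\pi(k_C)$ define a $G$-equivariant projection-valued measure on $\Omega$. By strict convexity, the projection attached to $\{\eps\}$ is the projection onto the $N$-invariant vectors.

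We use the standard description of such a system of imprimitivity \cite[Chapter VI]{Var}. Suppose that $\Hi$ is separable, and replace $\pi$ by a countably infinite multiple. Then $\Hi=L^2(\Omega,\nu;\Ki)$, where $\nu$ is a quasi-invariant probability measure and $\Ki$ is a separable Hilbert space. The operator $\pi(k_C)$ is multiplication by $\omega(k_C)$, and
\begin{equation}\label{e-model}
(\pi(g)\xi)(\omega)=\rho_g(\omega)\,U(g,\omega)\,\xi(g^{-1}\omega),\qquad
\rho_g=\Big(\frac{\mathrm{d}g_*\nu}{\mathrm{d}\nu}\Big)^{1/2},
\end{equation}
with $U$ a measurable cocycle of unitary operators of $\Ki$. Formula \eqref{e-model} defines an action of $G$ on all measurable maps $\Omega\to\Ki$. Since $G$ is countable, we may discard an invariant null set and assume that the cocycle identities hold everywhere.

\subsection{Discussion}\label{ss-discu}

The first result in the direction of Theorem \ref{t-solv}(b) is Delorme's theorem on connected solvable Lie groups \cite{Del}. Shalom \cite{Sha} deduced $\HFD$ for polycyclic groups, and also proved it for $\zz_2\wr\zz$. Cornulier \& Tessera \cite{CT} extended it to solvable groups of finite Pr\"ufer rank. Brieussel \& Zheng \cite{BZ} proved $\HT$ for extensions of $\zz$ by locally normally finite groups. Erschler \& Ozawa \cite{EO} gave a sufficient condition in terms of the probability that the random walk stays in a small ball at the diffusive scale.

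Polycyclic groups are Liouville \cite{Kai}. So are solvable groups of finite Pr\"ufer rank, by the bound on return probabilities in \cite{KL} and the criterion of \cite{SCZ}. Theorem \ref{t-solv}(b) therefore gives a common proof of $\HFD$ for these groups. Proposition \ref{p-rec} extends the theorem of Brieussel \& Zheng from $\zz$ to $\zz^2$. They also construct (locally finite)-by-$\zz$ groups without $\HFD$, so the FC hypothesis in that proposition cannot be replaced by local finiteness. The ``only if'' part of Corollary \ref{c-lamp} is essentially their argument for $\zz_2\wr\zz^d$, $d\ge3$.

For Theorem \ref{t-solv}(a), the closest earlier results are those of Tessera \cite{Tes} and Gournay \cite{Gou-mix,Gou-cuts}; see also Thom \cite{Thom}. They assume controlled F{\o}lner sets or further algebraic structure, and several of them apply to more general Banach spaces. Theorem \ref{t-solv}(a) applies in particular to $\zz_2\wr\zz^5$. Hence the harmonic function of \cite{AGK} is not of the form $g\mapsto\langle b(g),\xi\rangle$ with $b$ a harmonic cocycle in a mixing unitary representation.

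Several ingredients of the proof are borrowed. The scheme of truncating a function and then taking the limit of its random walk averages is that of \cite{Gou}. The truncation there is due to Holopainen \& Soardi \cite{HS}, and for $p=2$ the scheme is the classical proof that a Liouville network has no non-constant harmonic function of finite energy. Measurable primitives for cocycles of abelian groups go back to Guichardet \cite{Gui}. Marrakchi \& de la Salle \cite{MS} used non-linear functions of a cocycle on the Maharam extension to pass between $L^p$-spaces. What is added here is the identity of Lemma \ref{l-trunc}, which recovers the whole energy of a cocycle from one bounded truncation. It allows the classical argument to run without an invariant measure on $\Omega$ and without an isoperimetric hypothesis.

\section{Boundary values and random walks}\label{s-bv}

In this section $G$, $\mu$ and $N$ are fixed as in \S\ref{ss-prelim}.

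\subsection{Boundary characters}

\begin{dfn}
A point $\omega\in\Omega$ is a \emph{boundary character} if there is a non-zero bounded harmonic function $h:G\to\cc$ such that
\begin{equation}\label{e-eigen}
\frac1{|C|}\sum_{a\in C}h(ag)=\omega(k_C)\,h(g)
\end{equation}
for all $g\in G$ and all conjugacy classes $C$ of $N$. The set of boundary characters is denoted by $\Omega_\partial$.
\end{dfn}

For abelian $N$, these are the eigenvalues of $N$ in $L^\infty$ of the Poisson boundary. Constant functions show that $\eps\in\Omega_\partial$. Left translation of $h$ shows that $\Omega_\partial$ is $G$-invariant. It is a Borel set: for fixed $g$ and $n$, the characters which admit such an $h$ with $h(g)=1$ and $\|h\|_\infty\le n$ form a closed set.

The next lemma says that the random walk can drive a boundary character to the trivial one.

\begin{lem}\label{l-contract}
Let $\omega\in\Omega_\partial$. With positive probability,
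\[
\omega\big(k_{X_nCX_n^{-1}}\big)\longrightarrow1\qquad\text{for every conjugacy class $C$ of $N$.}
\]
\end{lem}

\begin{proof}
Let $h$ satisfy \eqref{e-eigen}. The bounded martingale $h(X_n)$ converges almost surely. Its limit is non-zero with positive probability, since $h\neq0$ and the walk can reach every element of $G$.

Given $a\in N$, choose $j\ge1$ with $\mu^{*j}(a)>0$. By orthogonality of martingale increments,
\[
\sum_n\mathbb{E}\,|h(X_na)-h(X_n)|^2\le\frac1{\mu^{*j}(a)}\sum_n\mathbb{E}\,|h(X_{n+j})-h(X_n)|^2<\infty .
\]
So $h(X_na)-h(X_n)\to0$ almost surely. Write $X_na=(X_naX_n^{-1})X_n$ and average over $a\in C$. By \eqref{e-eigen},
\[
\big(\omega(k_{X_nCX_n^{-1}})-1\big)\,h(X_n)\to0\quad\text{almost surely.}
\]
There are countably many classes, and the lemma follows.
\end{proof}

The rest of the section proves the following theorem and deduces Theorem \ref{t-main} from it.

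\begin{teo}\label{t-spec}
Let $b$ be a harmonic cocycle of a unitary representation of $G$. Then all values of $b$ lie in the spectral subspace of $\Omega_\partial$.
\end{teo}

The spectral subspace of $\Omega\setminus\Omega_\partial$ is invariant, so we may project $b$ to it. We may also place $b$ in one copy of an infinite multiple of the representation. Thus, until the end of the proof of Theorem \ref{t-spec}, we assume that $\pi$ is given by \eqref{e-model}, that $\nu(\Omega_\partial)=0$ and that $b$ is harmonic. We must show that $b=0$.

\subsection{Primitives and their truncations}

\begin{lem}\label{l-prim}
There is a measurable map $v:\Omega\to\Ki$ such that $b(g)=\pi(g)v-v$ for all $g\in G$.
\end{lem}

\begin{proof}
For a class $C$ put $\beta_C=|C|^{-1}\sum_{c\in C}b(c)$. Let $a\in N$. Since $aC=Ca$, the identities $b(ac)=b(a)+\pi(a)b(c)$ and $b(ca)=b(c)+\pi(c)b(a)$ have the same average over $c\in C$. This gives
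\[
(\pi(a)-1)\beta_C=(\pi(k_C)-1)\,b(a).
\]
Enumerate the classes. For $\omega\neq\eps$, let $C(\omega)$ be the first one with $\omega(k_C)\ne1$, and set
\[
v(\omega)=\frac{\beta_{C(\omega)}(\omega)}{\omega(k_{C(\omega)})-1}.
\]
This defines $v$ almost everywhere, since $\nu(\{\eps\})=0$. As $N$ acts trivially on $\Omega$, we get $b(a)=\pi(a)v-v$ for $a\in N$.

Now $b'(g)=b(g)-(\pi(g)v-v)$ is a cocycle with values in the measurable maps, and it vanishes on $N$. For $a\in N$ and $g\in G$,
\[
\pi(a)b'(g)=b'(ag)=b'(g\cdot g^{-1}ag)=b'(g).
\]
Hence $(\omega(k_C)-1)\,b'(g)(\omega)=0$ for every $C$, and $b'=0$.
\end{proof}

Because of the factor $\rho_g$ in \eqref{e-model}, truncating $v$ at a fixed level does not commute with $G$. We therefore truncate at all levels at once. Let
\[
Z=\Omega\times(0,\infty),\qquad \mathrm{d}m=r\dd r\dd\nu(\omega),\qquad
g^{-1}(\omega,r)=\big(g^{-1}\omega,\ r/\rho_g(\omega)\big).
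\]
This is the Maharam extension. The substitution $r=\rho_g(\omega)r'$ shows that $G$ preserves $m$. The subgroup $N$ acts trivially on $Z$.

On measurable maps $F:Z\to\Ki$ define
\[
(gF)(z)=U(g,\omega)F(g^{-1}z),\qquad \nabla F(s,z)=(sF-F)(z),\qquad z=(\omega,r).
\]
Scalar functions are translated by the same formula without $U$. Norms and scalar products of gradients are taken in $L^2(G\times Z,\mu\otimes m)$. The norm of $\Ki$ is written $|\cdot|$.

Put $V(\omega,r)=v(\omega)/r$. Then
\[
(gV)(\omega,r)=\frac{(\pi(g)v)(\omega)}r,\qquad \nabla V(s,\omega,r)=\frac{b(s)(\omega)}r .
\]
The gradient of $V$ need not be square integrable. It is so on the set
\[
\Ed=\big\{(s,z):\ z\in T\ \text{ or }\ s^{-1}z\in T\big\},\qquad\text{where } T=\{z:\tfrac12\le|V(z)|\le4\}.
\]

\begin{lem}\label{l-orth}
We have $\one_\Ed\nabla V\in L^2$. If $u\in L^2(Z,m;\Ki)$ vanishes outside $T$, then $\nabla u$ vanishes outside $\Ed$ and $\langle\nabla V,\nabla u\rangle=0$.
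\end{lem}

\begin{proof}
Fix $s$ and $\omega$. The set of $r$ with $(s,\omega,r)\in\Ed$ is contained in two intervals, each of measure $\log8$ for $\mathrm{d}r/r$. Therefore
\[
\int_\Ed|\nabla V|^2\le2\log8\cdot\En(b).
\]
Let $u$ be as in the statement. The claim on the support of $\nabla u$ is clear. The integrals of $\langle sV-V,su\rangle$ and of $\langle sV-V,u\rangle$ over $G\times Z$ converge absolutely, by the Cauchy--Schwarz inequality on $\Ed$. Since $m$ is invariant and $\mu$ is symmetric, the first integral is the opposite of the second. So
\[
\langle\nabla V,\nabla u\rangle=-2\int_Z\Big\langle\sum_s\mu(s)(sV-V),\,u\Big\rangle\dd m .
\]
The sum vanishes almost everywhere because $b$ is harmonic.
\end{proof}

Choose Lipschitz functions $\theta,\theta_1\ge0$ on $[0,\infty)$ as follows. The function $\theta$ is supported in $[1,2]$ and satisfies $\int\theta(t)\dd t/t=1$. The function $\theta_1$ is supported in $[\frac12,4]$, is at most $1$, and equals $1$ on $[1,2]$. The map $\varphi(\xi)=\theta(|\xi|)\xi$ of $\Ki$ is bounded and Lipschitz, and it commutes with unitary operators. Define
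\[
W=\varphi\circ V,\qquad \chi=\theta_1(|V|).
\]
Then $W$ is bounded, $\chi$ vanishes outside $T$, and $\chi W=W$.

\begin{lem}\label{l-trunc}
The gradients $\nabla W$ and $\nabla\chi$ are square integrable and vanish outside $\Ed$. Moreover
\[
\langle\nabla V,\nabla W\rangle=\En(b).
\]
\end{lem}

\begin{proof}
We have $sW=\varphi(sV)$ and $s\chi=\theta_1(|sV|)$. So $|\nabla W|$ and $|\nabla\chi|$ are at most a constant times $\one_\Ed|\nabla V|$, and Lemma \ref{l-orth} gives the first assertion.

The normalisation of $\theta$ gives $\int_0^\infty\varphi(\xi/r)\dd r=\xi$ for every $\xi\in\Ki$. Hence, for $\xi,\eta\in\Ki$,
\[
\int_0^\infty\Big\langle\frac{\xi-\eta}r,\ \varphi\Big(\frac\xi r\Big)-\varphi\Big(\frac\eta r\Big)\Big\rangle\,r\dd r=|\xi-\eta|^2 .
\]
Apply this with $\xi=(\pi(s)v)(\omega)$ and $\eta=v(\omega)$, and integrate in $s$ and $\omega$. Fubini's theorem applies by the first assertion.
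\end{proof}

\subsection{Vanishing}

For a bounded measurable $F:Z\to\Ki$, let $PF=\sum_s\mu(s)\,sF$.

\begin{lem}\label{l-smooth}
If $F$ is bounded and $\nabla F\in L^2$, then $F-PF\in L^2(Z,m;\Ki)$ and $\|\nabla PF\|\le\|\nabla F\|$.
\end{lem}

\begin{proof}
On $L^2(Z,m;\Ki)$, the operator $\nabla$ has norm at most $2$. Its adjoint is
\[
\nabla^*\alpha=\sum_s\mu(s)\,(s^{-1}-1)\,\alpha(s,\cdot).
\]
Applying this formula to $\alpha=\nabla F$ gives $\nabla^*\nabla F=2(F-PF)$, which is therefore square integrable. Consequently $\nabla PF=(1-\frac12\nabla\nabla^*)\nabla F$. Since $0\le\frac12\nabla\nabla^*\le2$, the operator in parentheses has norm at most $1$.
\end{proof}

Set
\[
W_n=\frac1n\sum_{j=0}^{n-1}P^jW .
\]
By Lemma \ref{l-smooth} and induction,
\begin{equation}\label{e-Wn}
\sup|W_n|\le\sup|W|,\qquad\|\nabla W_n\|\le\|\nabla W\|,\qquad W-W_n\in L^2(Z,m;\Ki).
\end{equation}
The boundary value of $W$ is the limit of $W_n$. The next lemma shows that it is zero.

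\begin{lem}\label{l-bv}
For almost every $z\in Z$ and every $g\in G$, the sequence $(gW_n)(z)$ tends weakly to $0$ in $\Ki$.
\end{lem}

\begin{proof}
Fix $z=(\omega,r)$ with $\omega\notin\Omega_\partial$, and put $h_n(g)=(gW_n)(z)$. These $\Ki$-valued functions on $G$ are uniformly bounded. Since $PW_n-W_n=(P^nW-W)/n$,
\[
\Big|\sum_s\mu(s)h_n(gs)-h_n(g)\Big|\le\frac2n\sup|W| .
\]
For $a\in N$ we have $h_n(ag)=U(a,\omega)h_n(g)$. For almost every $\omega$, the average of $U(a,\omega)$ over a class $C$ is the scalar $\omega(k_C)$. So each $h_n$ satisfies \eqref{e-eigen}.

By a diagonal argument, every subsequence has a further subsequence which converges weakly at each point of $G$. Let $h$ be such a limit. For $\eta\in\Ki$, the function $\langle h(\cdot),\eta\rangle$ is bounded, harmonic and satisfies \eqref{e-eigen}. It is zero, because $\omega$ is not a boundary character. Thus $h=0$.
\end{proof}

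\begin{proof}[Proof of Theorem \ref{t-spec}]
By \eqref{e-Wn}, the map $\chi\,(W-W_n)=W-\chi W_n$ is square integrable, and it vanishes outside $T$. Lemmas \ref{l-orth} and \ref{l-trunc} give
\begin{equation}\label{e-key}
\En(b)=\langle\nabla V,\nabla W\rangle=\langle\one_\Ed\nabla V,\nabla(\chi W_n)\rangle\qquad\text{for all }n .
\end{equation}
We have
\[
\nabla(\chi W_n)=(s\chi)\,\nabla W_n+(\nabla\chi)\,W_n .
\]
By \eqref{e-Wn} and Lemma \ref{l-trunc}, this sequence is bounded in $L^2$ and in $L^\infty$. By Lemma \ref{l-bv}, it tends weakly to $0$ in $\Ki$ at almost every point. Dominated convergence shows that its scalar product with any simple function supported on a set of finite measure tends to $0$. Such functions are dense, so the sequence tends weakly to $0$ in $L^2$.

Since $\one_\Ed\nabla V\in L^2$, the right-hand side of \eqref{e-key} tends to $0$. Hence $\En(b)=0$ and $b=0$.
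\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $\mu$ be admissible. Choose a non-zero harmonic cocycle $b$ and a non-zero value $\eta$ of $b$. Let $\lambda$ be the spectral measure of $\eta$. By Theorem \ref{t-spec} and the absence of $N$-invariant vectors, $\lambda$ is carried by $\Omega_\partial\setminus\{\eps\}$.

In particular there is a boundary character $\omega\ne\eps$. A function $h\neq0$ satisfying \eqref{e-eigen} for this $\omega$ is not $N$-invariant. This is the first assertion.

For the second, apply Lemma \ref{l-contract} and Fubini's theorem. They give a trajectory $(g_n)$ of the walk and a Borel set $\Omega'$ with $\lambda(\Omega')>0$ such that $\omega(k_{g_nCg_n^{-1}})\to1$ for all $\omega\in\Omega'$ and all $C$. Let $\xi$ be the projection of $\eta$ to the spectral subspace of $\Omega'$, normalised to have length one. By dominated convergence,
\[
\frac1{|C|}\sum_{a\in C}\langle\pi(g_nag_n^{-1})\xi,\xi\rangle\longrightarrow1 .
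\]
This is an average of $|C|$ numbers of modulus at most $1$. So each of them tends to $1$, which means that $\pi(g_nag_n^{-1})\xi\to\xi$.
\end{proof}

\section{Consequences}\label{s-cons}

\subsection{Normal subgroups and solvable groups}

\begin{teo}\label{t-mild}
If a finitely generated group $G$ has an infinite normal FC-subgroup, then $\rH(G,\pi)=0$ for every mildly mixing $\pi$.
\end{teo}

\begin{proof}
Let $N$ be the subgroup. As $N$ is infinite and $\pi$ is mildly mixing, there are no non-zero $N$-invariant vectors. Suppose that $\rH(G,\pi)\ne0$, and let $\xi$ and $(g_n)$ be given by Theorem \ref{t-main}. For each $j$, conjugating $j$ distinct elements of $N$ by a suitable $g_n$ gives $j$ distinct elements which move $\xi$ by less than $1/j$. We can thus choose pairwise distinct $a_j\in N$ with $\pi(a_j)\xi\to\xi$. This contradicts mild mixing.
\end{proof}

Let $N'\subset N$ be normal subgroups of $G$. A homomorphism $f:N/N'\to\Hi$ is \emph{equivariant} if $f(gag^{-1})=\pi(g)f(a)$ for all $g\in G$ and $a\in N$.

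\begin{teo}\label{t-series}
Let $G$ be a Liouville group, and let $G=N_0\supset N_1\supset\dots\supset N_l=\{e\}$ be normal subgroups of $G$ such that each $N_i/N_{i+1}$ is an FC-group. If $\rH(G,\pi)\ne0$, then for some $i$ there is a non-zero equivariant homomorphism $N_i/N_{i+1}\to\Hi$.
\end{teo}

\begin{proof}
Fix an admissible $\mu$ without non-constant bounded harmonic functions. Suppose that there is no such homomorphism, and let $b$ be a harmonic cocycle. Replace $\Hi$ by the closed span of $b(G)$. We show by descending induction on $i$ that $\pi$ is trivial on $N_i$ and that $b$ vanishes on $N_i$. This is clear for $i=l$.

Assume it for $i+1$. Then $\pi$ and $b$ factor through $G/N_{i+1}$, and $b$ is harmonic for the image of $\mu$. Bounded harmonic functions on this quotient lift to $G$, so they are constant. The only boundary character of $N_i/N_{i+1}$ is therefore the trivial one. By Theorem \ref{t-spec}, all values of $b$ are $N_i$-invariant, so $\pi$ is trivial on $N_i$. It follows that $b$ is a homomorphism on $N_i$, and that
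\[
b(gag^{-1})=b(g)+\pi(g)b(a)-\pi(gag^{-1})b(g)=\pi(g)b(a)\qquad(a\in N_i).
\]
By assumption $b$ vanishes on $N_i$. The case $i=0$ gives $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-solv}]
Let $N_1$ be a solvable normal subgroup of finite index in $G=N_0$, and let $N_{i+1}=[N_i,N_i]$ for $i\ge1$. All these subgroups are normal in $G$.

(a) The last infinite term of this series has a finite commutator subgroup, so it is an FC-group. Apply Theorem \ref{t-mild}.

(b) Each $N_i/N_{i+1}$ is finite, or abelian of finite torsion-free rank. The image of an equivariant homomorphism $N_i/N_{i+1}\to\Hi$ therefore spans a finite-dimensional invariant subspace. If $\pi$ is weakly mixing, this subspace is zero. Apply Theorem \ref{t-series}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-qi}]
We use three published facts. Property $\HFD$ is a quasi-isometry invariant of finitely generated amenable groups, and an infinite amenable group with $\HFD$ has a finite index subgroup which surjects onto $\zz$ \cite[\S4.3]{Sha}. The Hirsch length is a quasi-isometry invariant of finitely generated solvable groups \cite{Sau}.

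The first assertion follows from Theorem \ref{t-solv}(b) and the first two facts. For the second, a solvable group quasi-isometric to $G$ has finite Hirsch length and does not have $\HFD$. By Theorem \ref{t-solv}(b), it is not Liouville.
\end{proof}

\subsection{Lamplighter groups}

\begin{prop}\label{p-rec}
Let $G$ be finitely generated and let $N\lhd G$ be a torsion FC-group. If $G/N$ is virtually $\zz^d$ with $d\le2$, then $G$ has $\HFD$. If $G/N\cong\zz^d$ with $d\le2$, then $G$ has $\HT$.
\end{prop}

\begin{proof}
Take $\mu$ finitely supported. The walk is recurrent on $G/N$, so almost surely $X_n\in N$ for infinitely many $n$. At these times $X_nCX_n^{-1}=C$ for every class $C$ of $N$. By Lemma \ref{l-contract}, $\Omega_\partial=\{\eps\}$.

Let $b\ne0$ be a harmonic cocycle, and restrict $\pi$ to the closed span of its values. By Theorem \ref{t-spec}, $\pi$ is then trivial on $N$. So $b$ is a homomorphism on the torsion group $N$, and it vanishes there. Thus $b$ is a non-zero harmonic cocycle of $G/N$.

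This quotient is virtually abelian, hence Liouville. By the proof of Theorem \ref{t-solv}(b), $\pi$ has a non-zero finite-dimensional subrepresentation. If $G/N\cong\zz^d$, Theorem \ref{t-series} gives a non-zero equivariant homomorphism $\zz^d\to\Hi$, whose values are invariant vectors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-lamp}]
The subgroup $\bigoplus_HF$ is a torsion FC-group, so Proposition \ref{p-rec} gives the positive statements.

Suppose that $H$ is neither virtually $\zz$ nor virtually $\zz^2$. By Varopoulos' theorem \cite[\S3]{Woe} its Cayley graph is transient. So there is a constant $K$ such that $|\xi(e)|\le K\|\nabla\xi\|_2$ for every square summable vector-valued function $\xi$ on $H$.

Let $\sigma$ be a non-trivial irreducible unitary representation of $F$ on a space $\Ki$, and let $u\in\Ki$ be a unit vector. Let $F\wr H$ act on maps $H\to\Ki$ as follows: $H$ acts by translations, and the copy of $F$ at $x$ acts by $\sigma$ on the value at $x$. The resulting representation $\pi$ on $\ell^2(H;\Ki)$ is weakly mixing, since its restriction to $H$ is a multiple of the regular representation. Regard $u$ as a constant map. Then $b(g)=\pi(g)u-u$ is a cocycle with values in $\ell^2(H;\Ki)$, and it vanishes on $H$.

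Assume that $\partial\xi_n\to b$. Evaluating on the copy of $F$ at $e$ gives $(\sigma(f)-1)(\xi_n(e)-u)\to0$ for all $f\in F$, so $\xi_n(e)\to u$. Evaluating on the generators of $H$ gives $\|\nabla\xi_n\|_2\to0$, where the edges of the Cayley graph are the pairs $(x,sx)$. This contradicts transience. Hence $\rH(F\wr H,\pi)\neq0$.
\end{proof}

\subsection{Baumslag's groups}

Put $d=2k$, and let $e_1,f_1,\dots,e_k,f_k$ be the basis of $\zz^d$ which corresponds to $x_1,y_1,\dots,x_k,y_k$. The dual of $A_k$ is the space $\Omega$ of configurations $\omega:\zz^d\to\ff_2$ such that
\begin{equation}\label{e-dots}
\omega(w)+\omega(w+e_i)+\omega(w+f_i)=0\qquad(w\in\zz^d,\ 1\le i\le k).
\end{equation}
For $k=1$ this is Ledrappier's system \cite{Led}. Squaring the relation $1+x_i+y_i=0$ repeatedly shows that \eqref{e-dots} also holds with $2^je_i$ and $2^jf_i$ in place of $e_i$ and $f_i$.

The monomial with exponent $w$ is sent by $\omega$ to $(-1)^{\omega(w)}$. Let $a\in A_k$ be the monomial $1$. We take $\mu$ uniform on $\{a,\pm e_i,\pm f_i\}$, so that $X_n$ projects to a lazy simple random walk $S_n$ on $\zz^d$. Then $X_naX_n^{-1}$ is the monomial with exponent $S_n$.

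For $d\ge3$, the Green function $\mathsf{g}$ of the simple random walk on $\zz^d$ satisfies $\mathsf{g}(x,y)\asymp(1+|x-y|)^{2-d}$. Let $K$ be a finite set and $\sigma$ a probability measure on $K$. We use the standard consequence of the variational formula for capacity \cite[\S6.5]{LL}:
\begin{equation}\label{e-cap}
\mathbb{P}_x(\text{the walk hits }K)\ \ge\ \frac{\min_{y\in K}\mathsf{g}(x,y)}{\sum_{y,y'}\sigma(y)\sigma(y')\,\mathsf{g}(y,y')} .
\end{equation}
Note that $2^{d-2}=4^{k-1}$. One has $3^k>4^{k-1}$ for $k\le4$, and $3^k<4^{k-1}$ for $k\ge5$. A \emph{cube of side} $2^j$ is a translate of $\{1,\dots,2^j\}^d$.

\begin{lem}\label{l-frost}
Let $\omega\in\Omega$ and $w_0\in\operatorname{supp}\omega$. For every $n$ there is a probability measure $\sigma_n$ on $\operatorname{supp}\omega$, carried by $\{w:\|w-w_0\|_\infty<2^n\}$, which gives mass at most $3^{-k(n-j)}$ to every cube of side $2^j$, for $0\le j\le n$.
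\end{lem}

\begin{proof}
Fix $i$ and $j$, and let $w\in\operatorname{supp}\omega$. Three of the relations at scale $2^j$ in the $i$-th plane involve $w$. Each of them forces one more point $w+2^j\delta$ into the support. The vector $\delta$ belongs, respectively, to
\[
\{e_i,f_i\},\qquad\{-e_i,f_i-e_i\},\qquad\{-f_i,e_i-f_i\}.
\]
No class modulo $2$ meets all three of these sets. Together with $\delta=0$, we thus obtain three vectors $\delta$ in the $i$-th plane, with entries in $\{-1,0,1\}$ and distinct modulo $2$, such that $w+2^j\delta\in\operatorname{supp}\omega$. Fix such a triple for each $(w,i,j)$.

Start at $w_0$. For $j=0,\dots,n-1$, and for $i=1,\dots,k$ within each $j$, make one of the three moves uniformly at random. Let $\sigma_n$ be the law of the endpoint. It is carried by the required set.

Condition on the moves made at scales less than $2^j$. The remaining $3^{k(n-j)}$ sequences of moves lead to points in a single coset of $2^j\zz^d$. These points are distinct: if two sequences first differ at scale $2^{j'}$ in the $i$-th plane, their endpoints differ modulo $2^{j'+1}$ in that plane. A cube of side $2^j$ contains exactly one point of the coset, which gives the bound.
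\end{proof}

\begin{proof}[Proof of Theorem \ref{t-baum} for $k\le4$]
We claim that, for $\omega\ne0$, the walk $S_n$ almost surely visits $\operatorname{supp}\omega$ infinitely often. For $k=1$ this is recurrence of $\zz^2$. For $2\le k\le4$, Lemma \ref{l-frost} gives, for every $y$,
\[
\sum_{y'}\sigma_n(y')\,\mathsf{g}(y,y')\ \le\ K\sum_{j=0}^{n}\frac{3^{-k(n-j)}}{4^{(k-1)j}}\ \le\ K'\,2^{-n(d-2)},
\]
where $K$ and $K'$ depend only on $k$. The last step uses $3^k>4^{k-1}$. Given a starting point $x$, choose $n$ with $\|x-w_0\|_\infty\le2^n$. By \eqref{e-cap}, the walk from $x$ hits $\operatorname{supp}\omega$ with probability at least some $c>0$ which does not depend on $x$. The claim follows from L\'evy's zero--one law.

By Lemma \ref{l-contract}, applied to the class $\{a\}$, the only boundary character of $A_k$ is the trivial one. As in the proof of Proposition \ref{p-rec}, every harmonic cocycle then factors through $\zz^d$, and $\Gamma_k$ has $\HT$.
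\end{proof}

\begin{proof}[Proof of Theorem \ref{t-baum} for $k\ge5$]
We first construct an invariant measure on thin configurations. In $\zz^2$, with basis $e,f$, let
\[
D_n=\Big\{\sum_{j<n}2^j\delta_j:\ \delta_j\in\{0,-e,-f\}\Big\}.
\]
This discrete Sierpi\'nski gasket has $3^n$ points. It is the support of $(1+x^{-1}+y^{-1})^{2^n-1}$ over $\ff_2$. Since $(1+x^{-1}+y^{-1})^{2^n}$ has three terms, the indicator function of $D_n$ violates Ledrappier's relation at exactly three points. For $j\le n$ we have $D_n=D_j+2^jD_{n-j}$. So a cube of side $2^j$ in $\zz^d$ contains at most $4^k3^{kj}$ points of the product $D_n^k$. This bound also holds for $j>n$.

On the locally compact space $\ff_2^{\zz^d}\setminus\{0\}$, let $m_n$ be $3^{-kn}$ times the counting measure on the translates of $\one_{D_n^k}$. It is translation invariant, and it gives mass $1$ to the compact open set $L=\{\omega:\omega(0)=1\}$. The translates of $L$ cover the space, so a subsequence of $(m_n)$ converges vaguely to an invariant Radon measure $m$ with $m(L)=1$.

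The set where a given relation \eqref{e-dots} fails is compact and open, and its $m_n$-measure is $3^{1-n}$. Hence $m$ is carried by $\Omega$. The bound on the number of points in cubes is a closed condition, so it holds for the support of $m$-almost every $\omega$. As $3^k<4^{k-1}$, it follows that
\[
\kappa:=\int_L\ \sum_{w\in\operatorname{supp}\omega}\mathsf{g}(0,w)\dd m(\omega)\ \le\ K\sum_{j\ge0}\frac{3^{kj}}{4^{(k-1)j}}<\infty .
\]

Let $\Gamma_k$ act on functions on $\Omega$, with $\zz^d$ acting by translations and $A_k$ by multiplication by characters. Let $\pi$ be the resulting unitary representation on $L^2(\Omega,m)$. Let $R$ be the average of the $2d$ operators $\pi(\pm e_i)$, $\pi(\pm f_i)$. It is a self-adjoint contraction, and $\sum_n\langle R^n\one_L,\one_L\rangle=\kappa$. Apply the Cauchy--Schwarz inequality for the positive operator $1-tR$, with $0<t<1$, and let $t\to1$. This gives
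\begin{equation}\label{e-trans}
\Big|\int_L\xi\dd m\Big|^2\le\kappa\,\langle(1-R)\xi,\xi\rangle\qquad(\xi\in L^2(\Omega,m)).
\end{equation}

The representation $\pi$ is weakly mixing. Indeed, a non-zero finite-dimensional subrepresentation would contain an eigenvector $\xi\neq0$ of $\zz^d$. Then $|\xi|$ would be invariant. By \eqref{e-trans} it would vanish on $L$, hence on all translates of $L$, hence almost everywhere.

Finally, put $b(g)=\pi(g)\one-\one$, where $\one$ is the constant function. Then $b$ vanishes on $\zz^d$ and $b(a)=-2\cdot\one_L$, so $b$ is a cocycle with values in $L^2(\Omega,m)$. Suppose that $\partial\xi_n\to b$. Evaluating at $a$ gives $\xi_n\one_L\to\one_L$ in $L^2$. Evaluating on the basis of $\zz^d$ gives
\[
\langle(1-R)\xi_n,\xi_n\rangle=\frac1{2d}\sum_{i=1}^k\big(\|\partial\xi_n(e_i)\|^2+\|\partial\xi_n(f_i)\|^2\big)\longrightarrow0 .
\]
Since $m(L)=1$, this contradicts \eqref{e-trans}. Therefore $\rH(\Gamma_k,\pi)\ne0$, and $\Gamma_k$ does not have $\HFD$.
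\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AGK} G.~Amir, M.~Gerasimova and G.~Kozma, Harmonic functions with gradient going to zero, arXiv:2612.29557.

\bibitem{Bau} G.~Baumslag, Subgroups of finitely presented metabelian groups, \emph{J. Austral. Math. Soc.} \textbf{16} (1973), 98--110.

\bibitem{BZ} J.~Brieussel and T.~Zheng, Shalom's property $H_{\mathrm{FD}}$ and extensions by $\zz$ of locally finite groups, \emph{Israel J. Math.} \textbf{230} (2019), 45--70.

\bibitem{CG} J.~Cheeger and M.~Gromov, $L_2$-cohomology and group cohomology, \emph{Topology} \textbf{25} (1986), 189--215.

\bibitem{CT} Y.~Cornulier and R.~Tessera, On the vanishing of reduced 1-cohomology for Banach representations, \emph{Ann. Inst. Fourier} \textbf{70} (2020), 1951--2003.

\bibitem{Del} P.~Delorme, 1-cohomologie des repr\'esentations unitaires des groupes de Lie semi-simples et r\'esolubles. Produits tensoriels continus de repr\'esentations, \emph{Bull. Soc. Math. France} \textbf{105} (1977), 281--336.

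\bibitem{Ers} A.~Erschler, Liouville property for groups and manifolds, \emph{Invent. Math.} \textbf{155} (2004), 55--80.

\bibitem{EO} A.~Erschler and N.~Ozawa, Finite-dimensional representations constructed from random walks, \emph{Comment. Math. Helv.} \textbf{93} (2018), 555--586.

\bibitem{Gou} A.~Gournay, Boundary values, random walks, and $\ell^p$-cohomology in degree one, \emph{Groups Geom. Dyn.} \textbf{9} (2015); arXiv:1303.4091.

\bibitem{Gou-mix} A.~Gournay, Mixing, malnormal subgroups and cohomology in degree one, \emph{Groups Geom. Dyn.} \textbf{12} (2018); arXiv:1607.05056.

\bibitem{Gou-cuts} A.~Gournay, Cuts, flows and gradient conditions on harmonic functions, arXiv:2206.13275.

\bibitem{Gro} M.~Gromov, Asymptotic invariants of infinite groups, in \emph{Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{Gui} A.~Guichardet, Sur la cohomologie des groupes topologiques II, \emph{Bull. Sci. Math.} \textbf{96} (1972), 305--332.

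\bibitem{HS} I.~Holopainen and P.~M.~Soardi, $p$-harmonic functions on graphs and manifolds, \emph{Manuscripta Math.} \textbf{94} (1997), 95--110.

\bibitem{Kai} V.~A.~Kaimanovich, Poisson boundaries of random walks on discrete solvable groups, in \emph{Probability measures on groups X}, Plenum, 1991, 205--238.

\bibitem{KL} P.~Kropholler and K.~Lorensen, Virtually torsion-free covers of minimax groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{53} (2020), 125--171.

\bibitem{LL} G.~F.~Lawler and V.~Limic, \emph{Random walk: a modern introduction}, Cambridge Univ. Press, 2010.

\bibitem{Led} F.~Ledrappier, Un champ markovien peut \^etre d'entropie nulle et m\'elangeant, \emph{C. R. Acad. Sci. Paris S\'er. A} \textbf{287} (1978), 561--563.

\bibitem{MS} A.~Marrakchi and M.~de~la~Salle, Isometric actions on $L_p$-spaces: dependence on the value of $p$, \emph{Compos. Math.} \textbf{159} (2023), 1300--1313.

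\bibitem{Oza} N.~Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{51} (2018), 549--556.

\bibitem{SCZ} L.~Saloff-Coste and T.~Zheng, Random walks and isoperimetric profiles under moment conditions, \emph{Ann. Probab.} \textbf{44} (2016), 4133--4183.

\bibitem{Sau} R.~Sauer, Homological invariants and quasi-isometry, \emph{Geom. Funct. Anal.} \textbf{16} (2006), 476--515.

\bibitem{Sha} Y.~Shalom, Harmonic analysis, cohomology, and the large-scale geometry of amenable groups, \emph{Acta Math.} \textbf{192} (2004), 119--185.

\bibitem{Tes} R.~Tessera, Vanishing of the first reduced cohomology with values in an $L^p$-representation, \emph{Ann. Inst. Fourier} \textbf{59} (2009), 851--876.

\bibitem{Thom} A.~Thom, Sublinear growth of 1-cocycles and uniform convexity, arXiv:2603.22049.

\bibitem{Var} V.~S.~Varadarajan, \emph{Geometry of quantum theory}, second edition, Springer, 1985.

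\bibitem{Woe} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge Tracts in Math. 138, Cambridge Univ. Press, 2000.

\end{thebibliography}

\end{document}
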